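\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\pts}{\mathcal P}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\parag}[1]{\vspace{2mm}\noindent{\bf #1} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Distinct Distances Between a Small Set and a Large Set\\ on Two Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of distinct distances between $m$ points on one algebraic curve and $n\ge m$ points on another, in any dimension. Write $m=n^\eps$, where $\eps$ may tend to zero. We prove two results.

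(a) Either the two curves support sets with $O(m+n)$ distances, or all sufficiently large sets on them span $\Omega(n^{1+c\eps^2/\log^9(2/\eps)})$ distances. The same holds for the values of any real polynomial. The best previous gain in the exponent was exponentially small in $1/\eps$.

(b) The power $\eps^2$ is optimal. A circle and a line through its center belong to the second class, and support sets with $O(n^{1+C\eps^2})$ distances for all $m$ and $n$.

Thus, the optimal gain in the unbalanced Elekes--R\'onyai theorem over the reals is $\eps^{2+o(1)}$.
\end{abstract}

\section{Introduction}

In 1946, Erd\H os \cite{Erdos} asked how few distinct distances $n$ points in the plane can span. A square grid spans $O(n/\sqrt{\log n})$ distances, and Guth and Katz \cite{GK} proved the lower bound $\Omega(n/\log n)$. One way to explore the structure of sets with few distances is to confine the points to algebraic curves. For finite sets $\pts_1,\pts_2\subset\R^d$, let $D(\pts_1,\pts_2)$ be the number of distinct distances between a point of $\pts_1$ and a point of $\pts_2$.

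We use the terminology of Aldape, Liu, Pylypovych, Sheffer, and Vo \cite{ALPSV}. A \emph{configuration} is a pair of curves $(C_1,C_2)$. It \emph{spans few distances} if, for all $m$ and $n$, one can place $m$ points on $C_1$ and $n$ points on $C_2$ with $O(m+n)$ distances between them. Pach and de Zeeuw \cite{PdZ} showed that the only such configurations in $\R^2$ are parallel lines, orthogonal lines, and concentric circles. Aldape et al.\ found all such configurations among pairs of conics in $\R^3$ and among curves in perpendicular planes. See Baer-Erenfeld and Raz \cite{BR} for higher dimensions. The following dichotomy is proved in \cite{ALPSV}, extending the planar bound of \cite{PdZ}.

\begin{theorem}\label{th:ALPSV}
Let $(C_1,C_2)$ be a configuration in $\R^3$ that does not span few distances. Then all sets $\pts_1\subset C_1$ of $m$ points and $\pts_2\subset C_2$ of $n$ points satisfy
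\[ D(\pts_1,\pts_2)=\Omega(\min\{m^{2/3}n^{2/3},m^2,n^2\}). \]
\end{theorem}

Such bounds belong to the theory of expanding polynomials. A polynomial $f\in\R[x,y]$ is \emph{additive} if it has the form $F(u(x)+v(y))$, and \emph{multiplicative} if it has the form $F(u(x)v(y))$, for polynomials $F,u,v$. Elekes and R\'onyai \cite{ER} proved that every other polynomial takes a superlinear number of values on an $n\times n$ grid. Raz, Sharir, and Solymosi \cite{RSS} obtained the bound of Theorem \ref{th:ALPSV} for $m\times n$ grids, and Solymosi and Zahl \cite{SZ} raised the exponents $2/3$ to $3/4$. Pohoata \cite{Pohoata} recently showed that the number of values need not be nearly quadratic.

Throughout this work, we assume that $2\le m\le n$ and set
\[ \eps=\frac{\log m}{\log n}. \]
When $\eps\le 1/2$, the above bounds do not improve on the trivial $\Omega(n)$. Bays and Zou \cite{BZ} were the first to obtain expansion in this range.

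\begin{theorem}\label{th:BZ}
Let $f\in\C[x,y]$ be neither additive nor multiplicative, and fix $\eps>0$. For sufficiently large $n$, all $A,B\subset\C$ with $n^\eps\le|A|\le|B|=n$ satisfy $|f(A,B)|\ge n^{1+2^{-c/\eps}}$, where $c$ is an absolute constant.
\end{theorem}

We determine the correct dependence on $\eps$ over the reals, up to a power of $\log(2/\eps)$.

\parag{Our first result: a dichotomy for all set sizes.}
Our lower bound holds for every polynomial on every pair of curves. It is uniform in $\eps$.

\begin{theorem}[Few values or many values]\label{th:Main}
Let $C_1\subset\R^{d_1}$ and $C_2\subset\R^{d_2}$ be curves, and let $f$ be a real polynomial on $\R^{d_1}\times\R^{d_2}$. Then exactly one of the following holds.\\[2mm]
(a) For all $m$ and $n$, there exist $\pts_1\subset C_1$ and $\pts_2\subset C_2$ of sizes $m$ and $n$ with $|f(\pts_1,\pts_2)|\le m+n$.\\[2mm]
(b) There exist $c,m_0>0$, depending only on $f,C_1,C_2$, such that all $\pts_1\subset C_1$ and $\pts_2\subset C_2$ of sizes $m$ and $n$, with $m_0\le m\le n$, satisfy
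\begin{equation}\label{eq:Main}
|f(\pts_1,\pts_2)|\ge c\cdot n^{1+c\eps^2/\log^9(2/\eps)}.
\end{equation}
\end{theorem}

Taking $f$ to be the squared distance shows that \eqref{eq:Main} bounds $D(\pts_1,\pts_2)$ for every configuration in $\R^d$ that does not span few distances. Taking $C_1=C_2=\R$ and applying \cite{ER} shows that \eqref{eq:Main} holds for every real polynomial that is neither additive nor multiplicative.

\parag{Our second result: a matching construction.}
One might expect the true bound to be at least $nm^c=n^{1+c\eps}$. This already fails for a line and a circle.

\begin{theorem}[Nearly linear constructions]\label{th:Construction}
There exists an absolute constant $C$ such that the following hold for all $2\le m\le n$.\\[2mm]
(a) There exist $A,B\subset\R$ of sizes $m$ and $n$ such that $x^2+xy$ takes at most $2n^{1+C\eps^2}$ values on $A\times B$.\\[2mm]
(b) Let $C_2$ be a circle and let $C_1$ be a coplanar line through its center. Then there exist $m$ points on $C_1$ and $n$ points on $C_2$ that span at most $2n^{1+C\eps^2}$ distances. The same holds for the ellipse $C_1=\{x^2/2+y^2=1,\ z=0\}$ and the circle $C_2=\{x^2+z^2=1,\ y=0\}$ in $\R^3$.
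\end{theorem}

The polynomial $x^2+xy$ is neither additive nor multiplicative, and the configurations in (b) do not span few distances. Together, the two theorems also show how large $m$ must be to force a superlinear number of distances.

\begin{corollary}\label{co:Threshold}
Let $(C_1,C_2)$ be a configuration in $\R^d$ that does not span few distances. If $D(\pts_1,\pts_2)=O(n)$, then $\log m=O(\sqrt{\log n}\,(\log\log n)^{9/2})$. For the configurations of Theorem \ref{th:Construction}, one can have $D(\pts_1,\pts_2)\le 4n$ whenever $\log m\le c\sqrt{\log n}$.
\end{corollary}

\parag{Our technique.}
We view $f$ as a family of maps $f_a=f(a,\cdot)$ and study long compositions of these maps and their inverses. Composing the maps is also the starting point of Bays and Zou, and of Murphy's work on rich lines in grids \cite{Murphy}. Both use forms of the asymmetric Balog--Szemer\'edi--Gowers theorem, which cause an exponential loss. We avoid that theorem.

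Outside case (a) of Theorem \ref{th:Main}, there are two types of families. In the first, a critical value of $f_a$ moves with $a$. Then a long composition depends on its parameters in many independent ways. We combine this with a version for $r$ points of the proximity idea of Solymosi and Zahl \cite{SZ}, and obtain \eqref{eq:Main} without the logarithm.

In the second type, the family consists of affine maps in disguise. Here we pass to a number field and run a random walk on the large set. Some steps of the walk make the height of its slope grow, and other steps add ``digits'' to its position. The product formula lets us read many digits from the endpoint, so the set must be large. A link between entropy and heights for affine random walks appears in Breuillard and Varj\'u \cite{BV}. In our setting the steps are dependent, and the heights may lie on many scales or be close to zero. For small heights, we use a form of Bilu's equidistribution theorem \cite{Bilu} (see also \cite{FRL}).

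Our construction uses the boxes of integers and of units with which Bloom, Sawin, Schildkraut, and Zhelezov \cite{BSSZ} disproved the sum-product conjecture over $\R$. We arrange them in the shape of the F\o lner sets in \cite{Murphy}.

\parag{Open problems.}
We do not know whether the factor $\log^9(2/\eps)$ can be removed. We also do not treat complex point sets, which Theorem \ref{th:BZ} allows, and we do not improve the known bounds for $\eps$ close to $1$. Our examples are all of the affine type, which suggests the following question.
\begin{quote}
\emph{When a critical value of $f_a$ moves with $a$, is it true that $|f(\pts_1,\pts_2)|=\Omega(nm^c)$?}
\end{quote}

\parag{Paper structure.}
Section \ref{sec:prelim} collects background. Section \ref{sec:Types} divides the functions $f$ into three types. Section \ref{sec:Construction} contains the proof of Theorem \ref{th:Construction}. Sections \ref{sec:Branching} and \ref{sec:Affine} give the lower bounds for the two expanding types, and Section \ref{sec:Final} combines them to prove Theorem \ref{th:Main}.

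\section{Preliminaries}\label{sec:prelim}

Logarithms are natural. In Sections \ref{sec:Types}, \ref{sec:Branching}, and \ref{sec:Final}, constants may depend on $f,C_1,C_2$. In Sections \ref{sec:Construction} and \ref{sec:Affine} they are absolute.

\parag{Curves.}
A \emph{curve} is an irreducible real variety of dimension one. Its Zariski closure over $\C$ is an irreducible complex curve. Fix a coordinate that is not constant on the curve. After removing finitely many points, the curve is a union of finitely many smooth arcs, each parameterized by this coordinate (see \cite{BCR}). We use the following form of B\'ezout's theorem (see \cite[Chapter 8]{Fulton}).

\begin{theorem}\label{th:Bezout}
Let $V$ be an irreducible complex variety of degree $\Delta$. The common zero set in $V$ of $s$ polynomials of degree at most $k$ has at most $\Delta k^s$ isolated points.
\end{theorem}

\parag{Heights.}
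See \cite[Chapter 1]{BG} for the following. Let $\F$ be a number field. For each place $v$, let $|\cdot|_v$ extend the usual absolute value of $\mathbf Q_v$, and give $v$ the weight $[\F_v:\mathbf Q_v]/[\F:\mathbf Q]$. We write $\int$ for the weighted sum over all places, and $\|\cdot\|$ for the corresponding $L^1$ norm. The archimedean places have total weight one.

For $x\in\F^\times$, let $\ell(x)$ be the function $v\mapsto\log|x|_v$. The product formula states that $\int\ell(x)=0$. The \emph{height} of $x\in\F$ is $h(x)=\int\log\max\{1,|x|_v\}$. We have
\[ h(x)=h(1/x)=\tfrac12\|\ell(x)\|\quad(x\neq0),\qquad h(x_1+\dots+x_k)\le h(x_1)+\dots+h(x_k)+\log k. \]
By the \emph{distance} between $x,y\in\F^\times$ we mean $\|\ell(x)-\ell(y)\|=2h(x/y)$.

\parag{Entropy.}
We write $\Ent$ for Shannon entropy. Besides the chain rule and the data processing inequality, we use the following. Let $\xi$ take values in a finite set $S$. Let $E\subset S$ be determined by another random variable $\zeta$, and assume that $|E|\le\theta|S|$. Conditioning on whether $\xi\in E$ gives
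\begin{equation}\label{eq:Fano}
\Pr[\xi\in E]\cdot\log(1/\theta)\le\log|S|-\Ent(\xi\mid\zeta)+\log2.
\end{equation}

\section{Three types of functions}\label{sec:Types}

We first normalize $f$. On $C_1\times C_2$, write $f=\sum_{i=1}^Np_i(x)q_i(y)$ with real polynomials $p_i,q_i$ and with $N$ minimal. Then the $p_i$ are linearly independent on the complex closure $X$ of $C_1$. If the map $q=(q_1,\dots,q_N)$ is constant on $C_2$, then case (a) of Theorem \ref{th:Main} holds. Otherwise, $q$ has fibers of size $O(1)$ on $C_2$. Let $Y\subset\C^N$ be the complex closure of $q(C_2)$. We regard $f$ as the function $\sum_ip_i(x)y_i$ on $X\times Y$. By the independence of the $p_i$,
\begin{equation}\label{eq:Separates}
\text{for distinct $y,y'\in Y$, only finitely many $a\in X$ satisfy $f(a,y)=f(a,y')$.}
\end{equation}

Let $\overline Y$ be the smooth projective model of $Y$. Let $\mathcal D$ be the smallest divisor that bounds the poles of all the coordinates $y_i$, and set $d_0=\deg\mathcal D\ge1$. Let $X_0\subset X$ be a cofinite set of smooth points at which a fixed coordinate $x$ is a local coordinate. We remove finitely many points from $X_0$ whenever needed. Since the $p_i$ are independent, we may assume that $f_a=f(a,\cdot)$ has pole divisor exactly $\mathcal D$ for every $a\in X_0$. Thus, $f_a:\overline Y\to\mathbf P^1$ has degree $d_0$ and $O(1)$ critical points. We write $f_x$ and $f_y$ for the partial derivatives in local coordinates. The poles of $f_x(a,\cdot)$ are bounded by $\mathcal D$.

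\begin{lemma}\label{le:Types}
After shrinking $X_0$, the function $f$ has one of the following types.\\[2mm]
\emph{Special:} Either $f_x\equiv0$, or near every point of a dense Zariski open subset of $X\times Y$, the ratio $f_x/f_y$ is a function of $x$ times a function of $y$.\\[2mm]
\emph{Affine:} We have $\overline Y=\mathbf P^1$ with $\infty\in\mathcal D$. There exist a rational function $F$ of degree $d_0$ and nonconstant affine maps $g_a:\C\to\C$ such that $f_a=F\circ g_a$ for all $a\in X_0$. Each slope occurs for $O(1)$ values of $a$, and each point of $\C^2$ is on the graph of $g_a$ for $O(1)$ values of $a$.\\[2mm]
\emph{Branching:} Each $f_a$ with $a\in X_0$ has a critical point $y^*(a)\notin\mathcal D$ with two properties. The map $a\mapsto f_a(y^*(a))$ takes each value $O(1)$ times. There is no holomorphic $\Phi$ such that $f_x(a,\cdot)=\Phi\circ f_a$ near $y^*(a)$.
\end{lemma}
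\begin{proof}
Let $Z\subset X_0\times(\overline Y\setminus\mathcal D)$ be the set where $f_y=0$. It is a possibly empty union of curves, each of which dominates $X$.

\parag{The case where $f$ is not constant on some component $Z_1$ of $Z$.}
Choose $y^*(a)$ with $(a,y^*(a))\in Z_1$. The first branching property is then clear. Let
\[ \Sigma=\{(a,y,y')\ :\ y\neq y',\ f(a,y)=f(a,y'),\ f_x(a,y)=f_x(a,y')\}. \]
The map $f_a$ is not injective in any neighborhood of $y^*(a)$. Hence, if the second property fails for $a$, then $\Sigma$ has an infinite fiber over $a$. Assume that this happens for infinitely many $a$. Then $\Sigma$ has a two-dimensional component, and near a generic point of it $y'$ is a holomorphic function of $(a,y)$. Differentiating $f(a,y)=f(a,y')$ with respect to $a$ gives $f_y(a,y')\cdot\partial y'/\partial a=0$. At a generic point $f_y(a,y')\ne0$, so $y'$ does not depend on $a$. For a generic $y$, the points $y$ and $y'$ are distinct in $Y$, and this contradicts \eqref{eq:Separates}. Thus, $f$ has the branching type.

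\parag{The case where $f$ is constant on every component of $Z$.}
After shrinking $X_0$, near each point of $Z$ we can write $f=c+(y-y^*(a))^ju(a,y)$, where $c$ is a constant, $y^*$ and $u$ are holomorphic, and $u\ne0$. There $f_y$ vanishes to order $j-1$ and $f_x$ vanishes to at least this order. At a point of $\mathcal D$, the pole of $f_y$ has a higher order than that of $f_x$. Hence, $(f_x/f_y)\partial_y$ is a holomorphic vector field on $\overline Y$ that vanishes on $\mathcal D$, for every $a\in X_0$.

If these fields are all zero, then $f$ is special. Otherwise $\overline Y=\mathbf P^1$, since curves of positive genus have no nonzero holomorphic vector field with a zero. We place a point of $\mathcal D$ at infinity. Then $f_x=(\alpha(a)y+\beta(a))f_y$ with $\alpha,\beta$ holomorphic on $X_0$. Thus, $f$ is constant along the solutions of the linear equation $dy/dx=-\alpha y-\beta$. Fix $a_0\in X_0$ and set $F=f_{a_0}$. Solving the equation along a path from $a_0$ to $a$ gives an affine map $g$ with $f_a=F\circ g$.

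The pairs $(a,g)$ with $f_a=F\circ g$ form an algebraic set with finite nonempty fibers over $X_0$. Let $G$ be a component that dominates $X$, and write $g(y)=\lambda y+\tau$ on $G$. If $\lambda$ is constant on $G$, then locally $f_x/f_y=\tau'(a)/\lambda$. If $\lambda p+\tau=p'$ on all of $G$ for some $(p,p')\in\C^2$, then locally $f_x/f_y=(y-p)\lambda'(a)/\lambda(a)$. In both cases $f$ is special. In the remaining case, all the functions $\lambda-p'$ and $\lambda p+\tau-p'$ are nonzero rational functions of bounded degree on $G$. Each has $O(1)$ zeros, so $f$ has the affine type.
\end{proof}

\begin{lemma}\label{le:Special}
If $f$ has the special type, then case (a) of Theorem \ref{th:Main} holds.
\end{lemma}
\begin{proof}
This is clear when $f_x\equiv0$. Otherwise, choose short generic arcs of $C_1$ and $C_2$ with real parameters $s$ and $t$. On these arcs $f_s/f_t=\alpha(s)\beta(t)\neq0$. This ratio is real, so we may take $\alpha$ and $\beta$ to be real. Let $\phi_1'=\alpha$ and $\phi_2'=1/\beta$. The gradients of $f$ and of $\phi_1(s)+\phi_2(t)$ are parallel, so locally $f=\phi_3(\phi_1(s)+\phi_2(t))$. As in \cite{ALPSV}, we choose points whose images under $\phi_1$ and $\phi_2$ are arithmetic progressions with the same difference. Then $f$ takes at most $m+n-1$ values.
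\end{proof}

\section{Configurations with a nearly linear number of distances}\label{sec:Construction}

In this section, we prove Theorem \ref{th:Construction}. There is a totally real number field with an infinite unramified totally real $2$-tower (see Martinet \cite{Martinet}). Hence, there are constants $d_*\ge2$ and $C_*$ such that, for every $d=2^jd_*$, some totally real field $\F$ has degree $d$ and discriminant $\Delta_\F\le C_*^d$. We fix one embedding $\F\subset\R$.

Let $Q(s)$ be the set of algebraic integers of $\F$ whose conjugates are all in $[-s,s]$. Let $U(s)$ be the set of units $u$ with $|\log|\sigma(u)||\le s$ for every embedding $\sigma$. Note that $U(s)\subset Q(e^s)$. By \cite[Section 3]{BSSZ}, for $s\ge1$ we have
\begin{equation}\label{eq:Boxes}
|Q(s)|\le(2s+1)^d\qquad\text{and}\qquad|U(s)|\ge s^{d-1}d^{-1/2}\Delta_\F^{-1}.
\end{equation}
We also have
\begin{equation}\label{eq:Doubling}
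|Q(2s)|\le4^d|Q(s)|\qquad\text{and}\qquad|U(2s)|\le4^d|U(s)|.
\end{equation}
Indeed, split $[-2s,2s]^d$ into $4^d$ cubes of side $s$. Two integers whose vectors of conjugates are in the same cube have their difference in $Q(s)$. Two units whose logarithmic vectors are in the same cube have their ratio in $U(s)$.

\begin{proof}[Proof of Theorem \ref{th:Construction}]
(a) Choose $\F$ with $2^d\ge m$ and $d=O(\log m)$. By \eqref{eq:Boxes}, there is an absolute constant $s\ge1$ with $|U(s)|\ge2^d$. Let $A$ be a set of $m$ elements of $U(s)$.

Let $J$ be a positive integer and let $\theta\in\R$ be transcendental. For $0\le j\le J$, set
\[ U_j=U((J+j)s),\qquad Q_j=Q((J+j)e^{2Js}),\qquad B_j=\{u(\theta+p)\ :\ u\in U_j,\ p\in Q_j\}. \]
Since $\theta$ is transcendental, $|B_j|=|U_j||Q_j|$.\footnote{A generic shift is used for the same purpose in one of the proofs described in \cite{Huang}.} Consider $j<J$, $a\in A$, and $b=u(\theta+p)\in B_j$. Then $au\in U_{j+1}$ and $a/u\in Q(e^{2Js})$, so
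\[ a^2+ab=au(\theta+p+a/u)\in B_{j+1}. \]
By \eqref{eq:Doubling}, $|B_J|\le16^d|B_0|$. Thus, some $j<J$ satisfies $|B_{j+1}|\le16^{d/J}|B_j|$.

By \eqref{eq:Boxes}, $|B_J|\le m^{C'J}$ for an absolute constant $C'$. If $\eps>1/C'$, then the trivial bound $mn\le n^{1+C'\eps^2}$ suffices. Otherwise, take $J=\lfloor1/(C'\eps)\rfloor$. Then $|B_j|\le n$ and $16^{d/J}=m^{O(\eps)}=n^{O(\eps^2)}$. Take $\lceil n/|B_j|\rceil$ versions of $B_j$ with algebraically independent values of $\theta$. They are disjoint, and we let $B$ consist of $n$ points of their union. Then $x^2+xy$ takes at most $2n\cdot16^{d/J}$ values on $A\times B$.

(b) We may assume that the line is the $x$-axis and the circle is the unit circle. The squared distance between points with $x$-coordinates $s\in C_1$ and $t\in C_2$ is $s^2-2st+1$. For the ellipse and the circle, it is $s^2/2-2st+2$. Fix a small $\kappa>0$. For $a\in A$ and $b\in B$, take $s=\kappa a$, and take $t=-\kappa b/2$ or $t=-\kappa b/4$, respectively. The squared distance is then an affine function of $a^2+ab$.
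\end{proof}

The two formulas in part (b), together with the theorem of Elekes and R\'onyai, also show that these configurations do not span few distances.

\section{Many values for the branching type}\label{sec:Branching}

Let $I$ be a real arc of smooth points of $Y$, along which a fixed real coordinate $y$ is a local coordinate and is increasing. We order the points of $I$ by $y$.

\begin{theorem}\label{th:Branching}
Assume that $f$ has the branching type. Let $A\subset X_0$ be a set of $m$ real points and let $B\subset I$ be a set of $n$ points. Then $|f(A,B)|=\Omega(n^{1+c\eps^2})$ for a constant $c>0$.
\end{theorem}

We need some notation. A \emph{word} is a sequence $w=(a_1,a_1',\dots,a_r,a_r')$ of elements of $A$, which we call \emph{letters}. It defines the set
\[ \Gamma_w=\{(y_0,\dots,y_r)\in\overline Y^{r+1}\ :\ f_{a_i}(y_{i-1})=f_{a_i'}(y_i)\text{ for }1\le i\le r\}. \]
This is a union of projective curves, and each coordinate projection $\Gamma_w\to\overline Y$ has fibers of size at most $d_0^r$. We set $c_i=f_{a_i}(y_{i-1})$. A point of $\Gamma_w$ is \emph{regular} if no $y_{i-1}$ is a pole or a critical point of $f_{a_i}$, and no $y_i$ is a pole or a critical point of $f_{a_i'}$. There are $2^{O(r)}$ points that are not regular.

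We define regularity in the same way for a solution $(y_0,\dots,y_{j-1})$ of the first $j-1$ equations, including the condition on $y_{j-1}$ and $a_j$. Let $E_j$ be the set of values of $c_j$ at such solutions that are not regular. This set has size $2^{O(j)}$ and depends only on the letters before $a_j'$. We say that $w$ is \emph{admissible} if $f_{a_j'}(y^*(a_j'))\notin E_j$ for every $j$. Given the earlier letters, this rules out $2^{O(j)}$ choices of $a_j'$.

Near a regular point, $y_r$ is a holomorphic function of $y_0$ and the letters. Its derivative with respect to $a_i'$ is
\[ J_i=-f_x(a_i',y_i)\cdot\frac{dy_r}{dc_i}, \]
where the last derivative is taken along $\Gamma_w$ and $y_r$ is read in the coordinate $y$.

\begin{lemma}\label{le:Independent}
If $w$ is admissible, then every nontrivial linear combination of $J_1,\dots,J_r$ vanishes at $2^{O(r)}$ regular points of $\Gamma_w$.
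\end{lemma}
\begin{proof}
By the chain rule, each $J_i$ is a product of $O(r)$ factors, each a function of bounded degree of a single coordinate. Thus, a linear combination has $2^{O(r)}$ poles on the normalization of $\Gamma_w$. It suffices to show that it does not vanish identically on a component $\Gamma$.

Assume that it does, and let $j$ be the largest index with a nonzero coefficient. Dividing by $dy_r/dc_j$ gives an identity on $\Gamma$ of the form
\[ f_x(a_j',y_j)=\sum_{i<j}\theta_i\,f_x(a_i',y_i)\frac{dc_j}{dc_i}. \]
The projection $y_j:\Gamma\to\overline Y$ is onto, so we can consider a branch of $\Gamma$ above $y^*(a_j')$. At its center $c_j\notin E_j$, so $(y_0,\dots,y_{j-1})$ is regular. On this branch, $y_0,\dots,y_{j-1}$ are therefore holomorphic functions of $c_j$, and so is the right-hand side of the identity. Since $c_j=f_{a_j'}(y_j)$, this contradicts the second branching property.
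\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Branching}]
Set $K=\max\{2,|f(A,B)|/n\}$. Since $|f(A,B)|\ge n/d_0$, it suffices to show that $K=\Omega(n^{c\eps^2})$. Set $r=\lceil3/\eps\rceil\le4/\eps$, and let $C$ be a large constant. We may assume that
\begin{equation}\label{eq:Large}
m\ge KC^r\qquad\text{and}\qquad n\ge K^{Cr}.
\end{equation}
Indeed, if the first inequality fails, then either $K\ge\sqrt m$ or $n^{\eps^2}=m^\eps\le C^8$. If the second fails, then $K\ge m^{1/(4C)}$.

\parag{Many words with many paths.}
A \emph{path} of $w$ is a point of $\Gamma_w\cap B^{r+1}$. Consider the bipartite multigraph on $B$ and $f(A,B)$ in which every $(a,b)\in A\times B$ gives an edge from $b$ to $f(a,b)$, labeled $a$. Repeatedly delete points of $B$ of degree less than $m/4$ and values of degree less than $m/(4K)$. At least $mn/2$ edges remain, so at least $n/2$ points of $B$ remain. Each remaining value is incident to at least $m/(4d_0K)$ different labels. By \eqref{eq:Large}, at most half of these labels violate admissibility at any step.

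Walking in this graph gives at least $nm^{2r}K^{-O(r)}$ pairs of an admissible word and one of its paths. There are $m^{2r}$ words, and each has at most $nd_0^r$ paths. Thus, at least $m^{2r}K^{-O(r)}$ admissible words have at least $nK^{-O(r)}$ paths each. We call these words \emph{rich}.

\parag{Paths that are close together.}
Fix a rich word. By \eqref{eq:Large}, at least half of its paths are regular. The critical points of each $f_a$ cut $I$ into $O(1)$ intervals, on which $f_a$ is strictly monotone. We classify the regular paths by the intervals that they use for each of the $2r$ letters. Some class has at least $nK^{-O(r)}$ paths. In this class, $y_0$ determines the path and $y_r$ is a strictly monotone function of $y_0$.

Order the class by $y_0$ and cut it into consecutive groups of size $2^{O(r)}$, where this size exceeds the bound of Lemma \ref{le:Independent}. By \eqref{eq:Large}, there are at least $nK^{-O(r)}\ge1$ full groups. Different groups occupy disjoint intervals of $B$ at the start, and also at the end. Hence, in some group the starting points are among $K^{O(r)}$ consecutive points of $B$, and so are the endpoints. By Lemma \ref{le:Independent}, the vectors $(J_1,\dots,J_r)$ at the paths of this group span $\C^r$. We choose $r$ of these paths with linearly independent vectors.

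\parag{Counting the rich words.}
For each rich word, record $a_1,\dots,a_r$ and the starting points and endpoints of the $r$ chosen paths. There are at most $m^rn^2K^{O(r^2)}$ possible records. Given a record, the letters $a_1',\dots,a_r'$ and the inner points of the $r$ paths solve $r^2$ equations of bounded degree on $X^r\times Y^{r(r-1)}$. Since the paths are regular and their vectors are independent, the inverse function theorem shows that this solution is isolated. By Theorem \ref{th:Bezout}, each record comes from $2^{O(r^2)}$ rich words. We conclude that
\[ m^{2r}K^{-O(r)}\le m^rn^2K^{O(r^2)}. \]
Since $m^r\ge n^3$, this gives $n\le K^{O(r^2)}$. That is, $K\ge n^{c\eps^2}$.
\end{proof}

\section{Many values for the affine type}\label{sec:Affine}

For a set $S$ of maps, we write $S(B)=\bigcup_{g\in S}g(B)$.

\begin{theorem}\label{th:Affine}
Let $S$ be a set of $m$ affine maps of $\C$ with distinct nonzero slopes, such that no point of $\C^2$ is on more than $\sqrt m$ of their graphs. Then every set $B\subset\C$ of $n\ge m$ points satisfies
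\[ |S(B)|\ge\tfrac12\,n^{1+c\eps^2/\log^9(2/\eps)}. \]
\end{theorem}

We say that a finite nonempty set $B\subset\C$ is \emph{paired} if, for some $t\neq0$, it is a disjoint union of pairs $\{b,b+t\}$. We derive Theorem \ref{th:Affine} from the following result.

\begin{proposition}\label{pr:Paired}
Let $S$ be a set of $m$ affine maps of $\C$ with distinct nonzero slopes. Let $B$ be a paired set with $|S(B)|\le K|B|$, where $K\ge2$. If $R=\log m/\log K$ exceeds a large absolute constant, then
\[ \log|B|=\Omega\left(\frac{R\log m}{\log^9R}\right). \]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:Affine}]
Set $K=\max\{2,|S(B)|/n\}$. We may assume that $m\ge K^C$ for a large constant $C$, since otherwise we are done. We first find a large paired subset of $B$.

By Cauchy--Schwarz, the equation $g(b)=g'(b')$ has at least $m^2n/K$ solutions in $S^2\times B^2$. Hence, there exist $g\ne g'$ such that $u=g'^{-1}\circ g$ maps a set $B_1\subset B$ of size at least $n/(2K)$ into $B$. The map $u$ has a slope $\theta\ne1$ and a fixed point $p$.

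Again by Cauchy--Schwarz, at least $m^2n/(4K^3)$ triples $(b,g_1,g_0)\in B_1\times S^2$ satisfy $g_1(u(b))\in g_0(B)$. We sort them into at most $Knm$ classes according to $(g_1(b),g_0)$. There are at least $m^3n/(16K^7)$ pairs of triples $(b,g_1,g_0),(b',g_2,g_0)$ in a common class. Such a pair is determined by $(b,g_0,g_1,g_2)$, so at most $nm^{5/2}$ of the pairs satisfy $g_1(p)=g_2(p)$. Thus, some $g_0,g_1,g_2$ with $g_1(p)\neq g_2(p)$ appear with at least $n/(32K^7)$ values of $b$. For each of these, $g_1(b)=g_2(b')$ implies that
\[ g_1(u(b))-g_2(u(b'))=(1-\theta)(g_1(p)-g_2(p)). \]
Both terms on the left are in $g_0(B)$, and the right side is a nonzero constant. Applying $g_0^{-1}$, we find $t\neq0$ such that $B$ contains at least $n/(32K^7)$ pairs $\{x,x+t\}$. At least half of these can be chosen to be disjoint. Their union $B'$ is paired and satisfies $|S(B')|\le32K^8|B'|\le K^{13}|B'|$.

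Apply Proposition \ref{pr:Paired} to $B'$, with $R=\log m/(13\log K)$. It gives $R/\log^9R=O(1/\eps)$, so $R=O(\eps^{-1}\log^9(2/\eps))$. Thus, $\log K=\Omega(\eps^2\log n/\log^9(2/\eps))$.
\end{proof}

It remains to prove Proposition \ref{pr:Paired}. We prepare three lemmas, all about a number field $\F$. The first shows that elements of small height have few additive relations.

\begin{lemma}[Sums of small elements]\label{le:SmallSums}
There exists $c_0\in(0,1)$ with the following property. Let $k\ge1$, and let $M\subset\F^\times$ be a finite set with $\log|M|\ge k/c_0$ and with $\|\ell(\alpha)\|\le c_0/k$ for all $\alpha\in M$. Then every $z\in\F$ is the sum of at most $|M|^{8k/9}$ tuples in $M^k$.
\end{lemma}
\begin{proof}
Set $\delta=c_0/k$. Fix a complex embedding for each archimedean place. We view elements of $\F$ as complex functions on these places, which form a probability space. We use its norms $\|\cdot\|_1,\|\cdot\|_2$ and the inner product $\langle u,w\rangle=\operatorname{Re}\int u\overline w$. Set $u_\alpha=\alpha/|\alpha|$.

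\parag{Equidistribution.}
We claim that every $M'\subset M$ with $|M'|\ge2/\delta^2$ satisfies
\begin{equation}\label{eq:Bilu}
\Big\|\frac1{|M'|}\sum_{\alpha\in M'}u_\alpha\Big\|_2\le4\sqrt\delta.
\end{equation}
Set $x_\alpha=e^{-\delta/2-|\ell(\alpha)|}u_\alpha$. For $|\zeta|=1$ and $0<\varrho'\le\varrho\le1$, we have $|1-\varrho\zeta|^2\le|1-\varrho'\zeta|^2/\varrho'$. We apply this with $\zeta=u_\alpha\overline{u_\beta}$, $\varrho=e^{-|\ell(\alpha)-\ell(\beta)|}$, and $\varrho'=|x_\alpha x_\beta|$. At every archimedean place, it gives
\[ \log|\alpha-\beta|\le\tfrac32(|\ell(\alpha)|+|\ell(\beta)|)+\tfrac\delta2+\log|1-x_\alpha\overline{x_\beta}|. \]
At the other places, $\log|\alpha-\beta|_v\le|\ell(\alpha)|+|\ell(\beta)|$. By the product formula, the archimedean integral of $-\log|1-x_\alpha\overline{x_\beta}|$ is at most $4\delta$ when $\alpha\neq\beta$. It is at most $\log(2/\delta)$ when $\alpha=\beta$. Averaging over $\alpha,\beta\in M'$ and expanding the logarithm gives
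\[ \sum_{j\ge1}\frac1j\Big\|\frac1{|M'|}\sum_{\alpha\in M'}x_\alpha^j\Big\|_2^2\le5\delta. \]
Also, $|x_\alpha-u_\alpha|\le\min\{1,\delta/2+|\ell(\alpha)|\}$, so $\|x_\alpha-u_\alpha\|_2^2\le3\delta/2$. The term $j=1$ now yields \eqref{eq:Bilu}.

For a function $w$, define the \emph{list}
\[ \mathcal L(w)=\{\alpha\in M\ :\ |\langle u_\alpha,w\rangle|>4\sqrt\delta\,\|w\|_2\}. \]
Applying \eqref{eq:Bilu} to each sign shows that $|\mathcal L(w)|\le4/\delta^2$.

\parag{Typical sums.}
Consider $(\alpha_1,\dots,\alpha_k)\in M^k$. For $J\subset\{1,\dots,k\}$, set $W_J=\sum_{i\in J}u_{\alpha_i}$ and $T_J=\sum_{i\in J}\alpha_i$. Let $\phi(x)=\sqrt{k+|x|^2}$. An index $i$ is \emph{exceptional} if $\alpha_i\in\mathcal L(W_J)\cup\mathcal L(W_J/\phi(W_J))$ for some $J\subset\{1,\dots,i-1\}$.

Let $J$ contain no exceptional index. We add its elements in increasing order, and we assume that $c_0$ is small. Each step increases $\|W\|_2^2$ by at most $1+8\sqrt\delta\|W\|_2$. By induction, $\|W\|_2^2\le2k$ throughout. Hence, $|W|\le2\sqrt k$ on at least half of the places. The function $\phi$ is convex, and its Hessian is at least $1/(32\sqrt k)$ on the disc $|x|\le3\sqrt k$. By Taylor's formula, each step increases $\int\phi(W)$ by at least
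\[ \frac1{128\sqrt k}-4\sqrt\delta\ge\frac1{200\sqrt k}. \]
Assume now that $|J|\ge k/2$. Since $\phi(x)\le\sqrt k+|x|$, we get $\|W_J\|_1\ge\sqrt k/400$.

Let $w=T_J/|T_J|$, with $w=1$ if $T_J=0$. Outside a set of places of weight $\sqrt{c_0}$, we have $\sum_i|\ell(\alpha_i)|\le\sqrt{c_0}$, and so $|T_J-W_J|\le2\sqrt{c_0}$. Bounding the contribution of the remaining places by Cauchy--Schwarz gives
\[ \langle W_J,w\rangle\ge\|W_J\|_1-4\sqrt{c_0}-2c_0^{1/4}\sqrt{2k}\ge\sqrt k/800. \]
Thus, some $i\in J$ has $\langle u_{\alpha_i},w\rangle\ge1/(800\sqrt k)>4\sqrt\delta$. In other words, $\alpha_i$ is on a list that is determined by $T_J$.

\parag{Counting.}
Set $p=\lceil k/4\rceil$ and $N_0=2^k\cdot4/\delta^2\le|M|^{1/2}$. At most $2^kN_0^p|M|^{k-p}$ tuples have $p$ or more exceptional indices. Consider any other tuple with sum $z$, and let $J$ be its set of nonexceptional indices. Specifying $J$ and the entries outside $J$ determines $T_J$. We then specify an index $i\in J$ and an entry $\alpha_i$ from the list of $T_J$, in at most $N_0$ ways, and remove $i$ from $J$. Since initially $|J|>3k/4$, we can do this $p$ times. Finally, we specify the remaining entries. This gives the same bound $2^kN_0^p|M|^{k-p}$. The total is at most $2^{k+1}|M|^{7k/8}\le|M|^{8k/9}$.
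\end{proof}

The second lemma shows that a product of ratios $\lambda/\mu_j$ with a common numerator has large height, even when the $\mu_j$ are dependent. We set $C_0=4000$.

\begin{lemma}[Growth of the height]\label{le:Drift}
Let $K\ge2$, $s\ge1$, and $\Delta>0$. Let $\Lambda'\subset\F^\times$ be a finite set of at least $K^{C_0s}$ elements. Assume that their pairwise distances exceed $\Delta$, and that all are within distance $2\Delta$ of some $\lambda_0$. Then there exists a nonempty $\Lambda''\subset\Lambda'$ with the following property. Let $\lambda,\mu_1,\dots,\mu_s$ be random elements of $\Lambda''$ such that, for every $j$, the pair $(\lambda,\mu_j)$ has the same law as $(\mu_j,\lambda)$ and
\[ \Ent(\mu_j\mid\lambda,\mu_1,\dots,\mu_{j-1})\ge\log|\Lambda''|-s\log K. \]
Then
\[ \E\Big\|\sum_{j=1}^s(\ell(\lambda)-\ell(\mu_j))\Big\|=\Omega\left(\frac{s\Delta}{\log(2s)}\right). \]
\end{lemma}
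\begin{proof}
Set $a_\lambda=\ell(\lambda/\lambda_0)/\Delta$, so that $\|a_\lambda\|\le2$. Set $Y_j=\sum_{i\le j}(a_\lambda-a_{\mu_i})$. For $0\le i\le100$, let $\beta_i$ be the minimum of
\[ \max_{\lambda\in\Lambda''}\|(|a_\lambda|-w)^+\| \]
over all $\Lambda''\subset\Lambda'$ with $|\Lambda''|\ge|\Lambda'|^{1-i/200}$ and all functions $w\ge0$ with $\|w\|\le(20s)^i$. Only finitely many places matter, so the minimum exists. Since $2\ge\beta_0\ge\dots\ge\beta_{100}\ge0$, some $i<100$ has $\beta_{i+1}\ge\beta_i-1/50$. Fix $\Lambda''$ and $w$ that attain $\beta=\beta_i$, and set $W=(20s)^i$. Let $\bar a_\lambda$ be $a_\lambda$ truncated to the interval $[-w,w]$.

\parag{The case where $\beta\le1/4$.}
Distinct $\lambda,\mu\in\Lambda''$ satisfy $\|\bar a_\lambda-\bar a_\mu\|\ge1/2$. Set $u=w/W$ and
\[ \omega_\lambda=\operatorname{sgn}(\bar a_\lambda)\,\frac{\log(1+|\bar a_\lambda|/u)}{\log(1+W)}, \]
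with $\omega_\lambda=0$ where $w=0$. Then $|\omega_\lambda|\le1$, and at each place $\omega_\lambda$ is a nondecreasing function of $a_\lambda$. For $\lambda\ne\mu$, the mean value theorem and Cauchy--Schwarz give
\[ \int(\omega_\lambda-\omega_\mu)(a_\lambda-a_\mu)\ge\frac1{\log(1+W)}\int_{w>0}\frac{(\bar a_\lambda-\bar a_\mu)^2}{u+|\bar a_\lambda|+|\bar a_\mu|}\ge\frac1{20\log(1+W)}. \]
By \eqref{eq:Fano}, $\Pr[\mu_j\ne\lambda]\ge1/2$. By the symmetry of $(\lambda,\mu_j)$,
\[ \E\|Y_s\|\ge\sum_j\E\int\omega_\lambda(a_\lambda-a_{\mu_j})=\frac12\sum_j\E\int(\omega_\lambda-\omega_{\mu_j})(a_\lambda-a_{\mu_j})\ge\frac s{80\log(1+W)}. \]
This suffices, since $\log(1+W)=O(\log(2s))$.

\parag{The case where $\beta>1/4$.}
Set $u=w+|a_\lambda|$ and $Q_j=\|(|Y_j|-(s-j)u)^+\|$. Then $Q_0=0$ and $Q_s=\|Y_s\|$. Fix $j$, and set
\[ \psi=(|a_{\mu_j}|-w)^+,\qquad Z=Y_{j-1}+a_\lambda-\bar a_{\mu_j},\qquad\tau=(s-j)u,\qquad w'=|Y_{j-1}|+su. \]
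We have $|Z-Y_{j-1}|\le u$, so $\|(|Z|-\tau)^+\|\ge Q_{j-1}$ and $|Z|+\tau\le w'$. We also have $|Y_j|\ge\big||Z|-\psi\big|$. Checking the cases $\psi\le w'$ and $\psi>w'$ separately gives
\[ (|Y_j|-\tau)^+\ge(|Z|-\tau)^+-\psi+2(\psi-w')^+. \]
Thus, $Q_j\ge Q_{j-1}-\beta+2\|(|a_{\mu_j}|-w-w')^+\|$.

The function $w'$ is determined by $\lambda,\mu_1,\dots,\mu_{j-1}$, and $\|w+w'\|\le20sW$. By the definition of $\beta_{i+1}$, fewer than $|\Lambda''|\cdot|\Lambda'|^{-1/200}$ elements $\mu\in\Lambda''$ satisfy $\|(|a_\mu|-w-w')^+\|<\beta-1/50$. By \eqref{eq:Fano}, the probability that $\mu_j$ is one of them is at most $400/C_0=1/10$. Hence,
\[ \E(Q_j-Q_{j-1})\ge-\beta+1.8(\beta-0.02)>0.16, \]
and $\E\|Y_s\|\ge0.16s$.
\end{proof}

The third lemma reads summands from a weighted sum, when the weights grow in height.

\begin{lemma}[Reading a sum]\label{le:Reading}
Let $\gamma_0,\dots,\gamma_N\in\F^\times$ and $\eta\ge\log2$. There exist numbers $0\le\rho_j\le h(\gamma_j/\gamma_{j-1})$ with the following property. To each sequence $z_1,\dots,z_N\in\F$ with $h(z_j)\le\eta-\log2$, one can assign a set $\J\subset\{1,\dots,N\}$ of \emph{readable} indices such that:\\[2mm]
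(a) If $j$ is readable for two sequences with the same sum $T_j=\sum_{i\le j}\gamma_iz_i$, then they have the same $z_j$.\\[2mm]
(b) For all $0\le j_0<j_1\le N$,
\[ \sum_{j\in\J\cap(j_0,j_1]}\rho_j\ \ge\ h(\gamma_{j_1}/\gamma_{j_0})-\sum_{j\le j_0}\rho_j-6j_1\eta. \]
\end{lemma}
\begin{proof}
At each place, set $\sigma_j=\max_{i\le j}|\gamma_i|_v$. Set
\[ G_j=\int\log\sigma_j,\qquad\rho_j=G_j-G_{j-1},\qquad\Phi_j=\int\log\max\{\sigma_j,|T_j|_v\}. \]
Then $G_0=\Phi_0=0$ and $0\le\rho_j\le h(\gamma_j/\gamma_{j-1})$. Let $2_v$ be $2$ at archimedean places and $1$ elsewhere. The triangle inequality gives
\begin{equation}\label{eq:OneStep}
\max\{\sigma_j,|T_j|_v\}\le2_v\cdot\frac{\sigma_j}{\sigma_{j-1}}\cdot\max\{\sigma_{j-1},|T_j-\gamma_jz_j|_v\}\cdot\max\{1,|z_j|_v\}.
\end{equation}
Hence, $\Phi_j-\Phi_{j-1}\le\rho_j+\eta$, and $G_j\le\Phi_j\le G_j+j\eta$. We call $j$ readable if $\Phi_j-\Phi_{j-1}>\rho_j/2+3\eta$.

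(a) Consider two sequences with the same $T_j$ and with $j$th terms $z\neq z'$. At each place, set
\[ y=\max\{\sigma_j,|T_j|_v\},\quad x=\max\{\sigma_{j-1},|T_j-\gamma_jz|_v\},\quad x'=\max\{\sigma_{j-1},|T_j-\gamma_jz'|_v\}. \]
By \eqref{eq:OneStep}, $y\le2_v(\sigma_j/\sigma_{j-1})\min\{x,x'\}\max\{1,|z|_v,|z'|_v\}$. Since $|\gamma_j(z-z')|_v\le2_v\max\{x,x'\}$, we also have
\[ y\le2_v^2\max\{x,x'\}\max\{1,|z|_v\}\max\{1,|z-z'|_v^{-1}\}. \]
We multiply these two bounds, take logarithms, and integrate. The two values of $\Phi_j-\Phi_{j-1}$ then add up to at most
\[ \rho_j+3\log2+2h(z)+h(z')+h(z-z')\le\rho_j+5\eta. \]
Thus, $j$ is not readable for both sequences.

(b) Summing the increments of $\Phi$ over $(j_0,j_1]$ gives
\[ G_{j_1}-G_{j_0}-j_0\eta\le\Phi_{j_1}-\Phi_{j_0}\le\tfrac12(G_{j_1}-G_{j_0})+3(j_1-j_0)\eta+\tfrac12\sum_{j\in\J\cap(j_0,j_1]}\rho_j. \]
It remains to note that $G_{j_0}=\sum_{j\le j_0}\rho_j$, and that $G_{j_1}\ge h(\gamma_{j_1}/\gamma_{j_0})$ by the product formula.
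\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:Paired}]
Let $\Lambda$ be the set of slopes, and let $g_\lambda\in S$ be the map with slope $\lambda$. Let $\iota:B\to B$ swap the two points of each pair $\{b,b+t\}$. Consider the $\mathbf Q$-algebra generated by $B$, the coefficients of the maps, and the inverses of the slopes and of all nonzero differences within $B$ and within $\Lambda$. By the Nullstellensatz, it has a homomorphism to $\overline{\mathbf Q}$. This homomorphism preserves the hypotheses and the sizes of $B$ and $\Lambda$. We may thus assume that all these numbers are in a number field $\F$.

Set $L=\lceil\log R\rceil$ and $r=\lfloor R/L^5\rfloor$. It suffices to prove that
\begin{equation}\label{eq:Goal}
\log|B|=\Omega(rL^{-4}\log m).
\end{equation}
Let $V(x)$ be the largest number of elements of $\Lambda$ within distance $x$ of a single element of $\Lambda$. Let $\delta$ be the smallest $x\ge1/r$ with $V(x)\ge\sqrt m$. Let $M\subset\Lambda$ be a set of at least $\sqrt m$ elements within distance $\delta$ of some $\nu_0$. Set $k^*=\max\{1,\lfloor c_0/\delta\rfloor\}$. Below, $k$ is either $1$ or $k^*$.

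A \emph{digit} is a pair $(\epsilon,\alpha)\in\{\pm1\}\times M$. We claim that
\begin{equation}\label{eq:Digits}
\text{at most $(2|M|)^km^{-k/20}$ sequences of $k$ digits have a given sum $\textstyle\sum_i\epsilon_i\alpha_i$.}
\end{equation}
This is clear for $k=1$. For $k>1$, we have $k\le c_0r\le c_0\log|M|$. Lemma \ref{le:SmallSums}, applied to $(M\cup-M)/\nu_0$, then gives the bound $2^k(2|M|)^{8k/9}$, which implies \eqref{eq:Digits}.

\parag{The walk.}
We define a random walk on $B$ whose position is uniformly distributed at all times. It starts at a uniform point and makes two kinds of moves.

\emph{Slope steps} come in \emph{phases}. A phase has an alphabet $\Lambda''\subset\Lambda$. It begins by choosing a uniform $\lambda\in\Lambda''$, independently of the past, and it keeps this $\lambda$ throughout. To make a step from $b$, set $c=g_\lambda(b)$. Draw $(\mu,b')$ from the conditional law of $(\lambda,b)$ given $c$, independently of the rest of the past. Then move to $b'=g_\mu^{-1}(g_\lambda(b))$. The point $b'$ is uniform, and $(\lambda,\mu)$ has the same law as $(\mu,\lambda)$. Since $\Ent(\lambda,c)=\Ent(\lambda,b)$ and $c\in S(B)$, we have
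\begin{equation}\label{eq:Loss}
\Ent(\mu\mid\text{past})=\Ent(\lambda\mid c)\ge\Ent(\lambda\mid b)-\log K.
\end{equation}
By data processing, $\Ent(\lambda\mid b')\ge\Ent(\lambda\mid c)$.

A \emph{block} starts at $b$, chooses a fresh uniform $\nu\in M$, and sets $c=g_\nu(b)$. Let $\pi_c$ be the conditional law of $(\nu,b)$ given $c$. The following is repeated $k$ times: draw $(\alpha,x)$ from $\pi_c$, and replace $c$ with $g_\alpha(\iota(x))=c+\epsilon\alpha t$. This produces the digit $(\epsilon,\alpha)$. It preserves the law of $c$, since $\iota$ preserves the uniform measure. Finally, draw $(\nu',b')$ from $\pi_c$ and move to
\[ b'=g_{\nu'}^{-1}\Big(g_\nu(b)+t\sum_{i=1}^k\epsilon_i\alpha_i\Big). \]
As in \eqref{eq:Loss}, each digit and the letter $\nu'$ have entropy at least $\log|M|-\log K$ given the past.

A block depends on the past only through $b$. Thus, a block within a phase cannot decrease the entropy of $\lambda$ given the position. By induction, the $j$th step of a phase satisfies
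\begin{equation}\label{eq:Phase}
\Ent(\mu_j\mid\text{past})\ge\log|\Lambda''|-j\log K.
\end{equation}

\parag{An entropy inequality.}
Consider a fixed schedule with $N$ blocks and with phases of $s_1,s_2,\dots$ steps, which ends with a block. Let $\Psi$ consist of the starting point and all the letters $\lambda,\mu,\nu,\nu'$. Let $\Xi$ be the sequence of all $Nk$ digits. We bound $\Ent(\Xi,\Psi)$ from below by the chain rule. We bound $\Ent(\Psi)$ from above by the logarithm of the size of its range. This gives
\begin{equation}\label{eq:Lower}
\Ent(\Xi\mid\Psi)\ge Nk\log|M|-N(k+1)\log K-\sum_ls_l^2\log K.
\end{equation}

A slope step has slope $\lambda/\mu$, and a block has slope $\nu/\nu'$. Let $\gamma_j$ be the product of the slopes of all moves after the $j$th block, and let $\gamma_0$ be the product over all moves. Let $z_j=\sum_i\epsilon_i\alpha_i/\nu'$ be formed from the $j$th block. The endpoint of the walk is $t\sum_j\gamma_jz_j$ plus a function of $\Psi$. Each $\gamma_j$ is a function of $\Psi$. Since $h(\alpha/\nu')\le\delta$, Lemma \ref{le:Reading} applies with
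\[ \eta=k\delta+\log(2k). \]

Given $\Psi$, the endpoint, and the set $\J$, we count the possible $\Xi$ from the last block to the first. When we reach block $j$, we know $T_j$. If $j\in\J$, then $z_j$ is determined and \eqref{eq:Digits} applies. Therefore,
\[ \Ent(\Xi\mid\Psi)\le\log|B|+N\log2+Nk\log(2|M|)-\tfrac k{20}\,\E|\J|\log m. \]
Combining this with \eqref{eq:Lower} and $\log K=\log m/R$ gives
\begin{equation}\label{eq:Master}
\frac{\log|B|}{\log m}\ge\frac k{20}\,\E|\J|-\frac{4Nk}R-\frac1R\sum_ls_l^2.
\end{equation}

If the schedule is a single block, then $\Psi$ and the endpoint determine $z_1$. So \eqref{eq:Master} holds with $|\J|=1$, and $\log|B|=\Omega(k^*\log m)$. This proves \eqref{eq:Goal} when $k^*\ge r/(2L^3)$, and in particular when $\delta=1/r$. From now on, we assume that
\[ k^*<r/(2L^3)\qquad\text{and}\qquad\delta>1/r. \]
The latter implies that $V(\delta/2)<\sqrt m$.

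\parag{Choosing the alphabets.}
For $i\ge0$, set $y_i=\log V(2^{i-1}\delta)/(C_0\log K)$. This sequence is nondecreasing, starts below $R/(2C_0)$, and eventually equals $R/C_0$. Starting from $0$, we greedily form consecutive minimal intervals $[i',i]$ with $u=y_i-y_{i'}\ge1$. The numbers $u$ add up to at least $R/(2C_0)-1$.

We assign $s,\Delta,\Delta'$ to each interval, with $\Delta'=2^{i-1}\delta$. If $u<2$, we take $s=1$ and $\Delta=2^{i'-1}\delta$. If $u\ge2$, then minimality gives $y_i-y_{i-1}>u-1$, and we take $s=\lfloor y_i-y_{i-1}\rfloor$ and $\Delta=\Delta'/2$. In both cases, $s\ge u/4$ and $V(\Delta')/V(\Delta)\ge K^{C_0s}$. Inside a largest ball of radius $\Delta'$ in $\Lambda$, take a maximal set $\Lambda'$ with pairwise distances greater than $\Delta$. Then $|\Lambda'|\ge K^{C_0s}$.

Number the intervals in order, and keep the residue class modulo $10L+1$ with the largest sum of the numbers $s$. This sum is $\Omega(R/L)$, which exceeds $r$. By dropping the last intervals and decreasing one value of $s$, we obtain data $(\Lambda_l',s_l,\Delta_l,\Delta_l')$ for $l=1,2,\dots$ that satisfy
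\[ \sum_ls_l=r,\qquad\Delta_1\ge\delta/2,\qquad\Delta_l'\ge\delta,\qquad\Delta_{l+1}\ge R^6\Delta_l',\qquad\Delta_l'=2\Delta_l\ \text{ when }s_l>1. \]

For a phase, write $Y=\sum_j(\ell(\lambda)-\ell(\mu_j))$. Assume that a phase has an alphabet in $\Lambda_l'$, and that a block follows every $q$ of its steps. Let $(j_0,j_1]$ be the indices of these blocks. Since $h(\lambda/\mu)\le\Delta_l'$ and $h(\nu/\nu')\le\delta$, we have
\begin{equation}\label{eq:Gammas}
\rho_j\le q\Delta_l'+\delta\ \text{ for }j_0<j\le j_1,\qquad h(\gamma_{j_1}/\gamma_{j_0})\ge\tfrac12\|Y\|-(j_1-j_0)\delta.
\end{equation}

\parag{The case where $s_1\ge r/2$.}
Take $k=k^*$, $q=kL^3<r/2$, and $N=\lfloor s_1/q\rfloor$. We use one phase of $Nq$ steps, with a block after every $q$ steps. Its alphabet is the subset of $\Lambda_1'$ given by Lemma \ref{le:Drift} with $s=Nq$. By that lemma and \eqref{eq:Phase}, $\E\|Y\|=\Omega(Nq\Delta_1/L)$.

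Since $k\delta\ge c_0/2$ and $k\le R$, we have $\eta=O(Lk\delta)=O(q\Delta_1/L^2)$. Lemma \ref{le:Reading}(b) and \eqref{eq:Gammas} thus give
\[ \E\sum_{j\in\J}\rho_j\ge\tfrac12\E\|Y\|-N\delta-6N\eta=\Omega(Nq\Delta_1/L). \]
Each $\rho_j$ is at most $4q\Delta_1$, so $\E|\J|=\Omega(N/L)$. The first term of \eqref{eq:Master} is then $\Omega(Nk/L)$. The other two terms are negligible, since $(Nq)^2/R\le Nqr/R\le Nk/L^2$. Finally, $Nk=Nq/L^3\ge r/(4L^3)$. This proves \eqref{eq:Goal}.

\parag{The case where $s_1<r/2$.}
Take $k=q=1$ and run the phases $l=2,3,\dots$ in this order, where phase $l$ has $s_l$ steps. Then $r/2\le N\le r$. The alphabet of phase $l$ is $\Lambda_l'$ if $s_l=1$, and is given by Lemma \ref{le:Drift} otherwise.

For $l\ge2$, we have $\Delta_l\ge R^6\delta\ge R^5$, so $\eta\le2R^{-5}\Delta_l$. By \eqref{eq:Gammas}, the numbers $\rho_j$ of the earlier phases add up to at most $2R\Delta_{l-1}'\le2R^{-5}\Delta_l$. By Lemma \ref{le:Reading}(b), the readable indices of phase $l$ satisfy
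\[ \sum_{j\in\J\cap(j_0,j_1]}\rho_j\ge\tfrac12\|Y\|-R^{-3}\Delta_l. \]
If $s_l=1$, then \eqref{eq:Phase} and \eqref{eq:Fano} show that $\mu_1\neq\lambda$ with probability at least $1/2$. In that event $\|Y\|>\Delta_l$, so the block of this phase is readable. If $s_l>1$, then $\E\|Y\|=\Omega(s_l\Delta_l/L)$ and $\rho_j\le4\Delta_l$. In both cases, the expected number of readable indices in phase $l$ is $\Omega(s_l/L)$.

Thus, $\E|\J|=\Omega(N/L)$. Since $\sum_{l\ge2}s_l^2/R\le Nr/R\le N/L^5$, inequality \eqref{eq:Master} gives $\log|B|=\Omega(rL^{-1}\log m)$. This proves \eqref{eq:Goal} and completes the proof.
\end{proof}

\section{Few values or many values}\label{sec:Final}

\begin{proof}[Proof of Theorem \ref{th:Main}]
The two cases exclude each other, as seen by taking $m=n$ large. We normalize $f$ as in Section \ref{sec:Types} and apply Lemma \ref{le:Types}. If $f$ has the special type, then Lemma \ref{le:Special} gives case (a).

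Otherwise, consider $\pts_1$ and $\pts_2$ with $m_0\le m\le n$, where $m_0$ is large. The set $q(\pts_2)$ has size $\Omega(n)$, so some arc $I$ as in Section \ref{sec:Branching} contains a set $B$ of $\Omega(n)$ of its points. Let $A\subset\pts_1\cap X_0$ have size $\Omega(m)$ and at most $|B|$. Passing to such subsets changes $n$ and $\eps$ by constant factors, which affects only the constant $c$ in \eqref{eq:Main}.

If $f$ has the branching type, then Theorem \ref{th:Branching} implies \eqref{eq:Main}. If $f$ has the affine type, then we view $B$ as a subset of $\C=\overline Y\setminus\{\infty\}$. Among the maps $g_a$ with $a\in A$, we can choose a set $S$ of $\Omega(m)$ maps with distinct slopes. Only $O(1)$ of their graphs pass through any point, so Theorem \ref{th:Affine} applies. Since $F(S(B))\subset f(A,B)$, we get
\[ |f(\pts_1,\pts_2)|\ge|S(B)|/d_0, \]
which again implies \eqref{eq:Main}.
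\end{proof}

\begin{proof}[Proof of Corollary \ref{co:Threshold}]
We have $\eps^2\log n=\log^2m/\log n$ and $\log(2/\eps)=O(\log\log n)$. The first claim thus follows from Theorem \ref{th:Main}, and the second from Theorem \ref{th:Construction}.
\end{proof}

\end{document}
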